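# The Mordell–Lang theorem for abelian Anderson modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Mordell–Lang theorem for every abelian Anderson $t$-module of generic characteristic and every submodule of finite rank. For powers of a Drinfeld module this is the conjecture made by Denis in 1992. The theorem includes Manin–Mumford for all abelian $t$-modules. For pure modules we identify the exceptional subgroups. We also prove Poonen's Mordell–Weil theorem for all abelian $t$-modules, without extending the base field.

## 1. Introduction

Let $q$ be a power of a prime $p$, let $\theta$ be transcendental over $\mathbb F_q$, and let $\mathbf K\supset\mathbb F_q(\theta)$ be any algebraically closed field. A $t$-module of generic characteristic is a group $E=\mathbb G_a^d$ on which $t$ acts by an $\mathbb F_q$-linear endomorphism $\phi$ with $d\phi-\theta$ nilpotent. It is *abelian* if its motive is finitely generated over $\mathbf K[t]$. A submodule $\Gamma\subset E(\mathbf K)$ has *finite rank* if $\Gamma\otimes\mathbb F_q(t)$ has finite dimension.

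Denis [De] conjectured that the Zariski closure of any subset of such a $\Gamma$ is a finite union of translates of algebraic submodules.

### Previous results

The best results known to me are the following.

- Scanlon [Sc] proved the conjecture for the torsion of a power of one Drinfeld module. Binyamini, Novikov and Saettone [BNS] treated the torsion of a product of two Drinfeld modules of equal rank.
- Ghioca [G1, G2] treated powers of a Drinfeld module that cannot be defined over $\overline{\mathbb F_q(\theta)}$, for subvarieties containing no translate of a positive-dimensional subgroup.
- Ghioca and Tucker [GT] treated finitely generated $\Gamma$ of rank one in products of Drinfeld modules over global function fields.

These leave the conjecture open even for plane curves and the square of the Carlitz module.

For general $t$-modules the formulation needs a correction. Demangos [Dem] gave a subgroup with dense torsion that is stable under $t^p$ but not under $t$. He also recorded an example of Denis, in a product of Drinfeld modules of ranks $1$ and $p=2$, that is stable under no power of $t$. He proposed to allow sub-$t^j$-modules, and to assume that $E$ is uniformizable and that some power of $\phi$ has invertible leading coefficient.

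Chen and Maurischat [CM] showed that this last condition is equivalent, up to isomorphism, to purity. Combining this with a theorem of Kuan, they obtained Poonen's Mordell–Weil theorem [Po] for pure modules after a finite base extension.

### New results

All algebraic subgroups are taken reduced. Call a connected algebraic subgroup $H\subset E$ **special** if $H\cap E_{\rm tors}$ is Zariski dense in $H$.

**Theorem A.** *Let $E$ be an abelian $t$-module of generic characteristic over $\mathbf K$. Let $\Gamma\subset E(\mathbf K)$ be a submodule of finite rank, and let $X\subset E$ be a closed subvariety. Then the Zariski closure of $X\cap\Gamma$ is a finite union of translates $\gamma_i+H_i$, with $\gamma_i\in\Gamma$ and $H_i$ special.*

No purity or uniformizability is assumed. The class of subgroups cannot be made smaller, as $X=H$, $\Gamma=E_{\rm tors}$ shows.

An abelian module has finitely many positive rational *slopes* (§2.1). A pure module has only one. The slopes of a product of Drinfeld modules are proportional to the ranks of the factors. Call $E$ **non-resonant** if no ratio of two slopes equals $p^n$ with $n\ge1$.

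**Theorem B.** *Suppose that $E$ is non-resonant, for example pure, and that $(d\phi-\theta)^{p^\nu}=0$. Then the special subgroups are exactly the connected subgroups stable under $\mathbb F_q[t^{p^\nu}]$.*

**Corollary C.** *Let $E$ be a product of Drinfeld $\mathbf A$-modules of generic characteristic and ranks $r_1,\dots,r_d$, for any coefficient ring $\mathbf A$.*

1. *If no $r_i/r_j$ equals $p^n$ with $n\geq1$, the $H_i$ in Theorem A are algebraic $\mathbf A$-submodules. In particular, Denis's conjecture holds for every power of a Drinfeld module.*
2. *In general, fix a nonconstant $t\in\mathbf A$. The special subgroups are the connected subgroups that are stable, for some large $n$, under the endomorphism acting on the $i$-th factor as $t^{p^{\,n-v_p(r_i)}}$.*

**Theorem D.** *Let $E\neq0$ be an abelian $t$-module, of generic or special characteristic, over an infinite finitely generated field $K$. Then $E(K)$ is the direct sum of a finite module and a free $\mathbb F_q[t]$-module of rank $\aleph_0$.*

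Theorem A fails in special characteristic: take $\phi(x)=x^q$ on $\mathbb G_a^2$ and the points $(x^{q^n},x^{-q^n})$ with $x$ transcendental. Our proof is not effective.

### Method and credits

The main case is that of finitely generated $\Gamma$. Conjugate $\phi$ to a constant matrix by a matrix $\beta$ of Laurent series in the inverse Frobenius. If $\gamma\in\Gamma$ has large height, then $\beta\gamma$ is constant up to an error of much smaller height: it nearly equals its own Taylor expansion (§6). We construct a notion of algebraic dependence that applies to infinite series such as $\beta\gamma$ (§5). A rank computation then shows that the stabilizer of a subvariety of $X$ contains a subspace invariant under the monodromy of $\beta$ (§7). Such subspaces produce special subgroups (§4).

Several ingredients have known antecedents. Lemma 2.1 is a form of Maurischat's criterion [Ma]. The monodromy representation goes back to J.-K. Yu; see Zywina [Zy] and Mornev–Pink [MP]. The use of several points and an auxiliary function follows Vojta and Faltings, and Lemma 5.1 is an elementary case of Siu's bigness criterion. The use of derivations is inspired by the work of Buium and Hrushovski over function fields. In §8 we use Frobenius polynomials as Hrushovski and Scanlon did, and we follow Rössler's treatment of division points, as adapted in [G2].

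## 2. Preliminaries

From now on $\tau$ is the $p$-power Frobenius, $\sigma=\tau^{-1}$, and $A=\mathbb F_p[t]$. Passing from $\mathbb F_q$ to $\mathbb F_p$ preserves abelianness, torsion, finite generation and finite rank.

### 2.1. Expanding matrices

For a perfect ring $k$, let $D_k=k((\sigma))$ be the ring of skew Laurent series. Put $|a|=p^{\deg_\tau a}$, and give matrices the maximum norm. If $k$ is a field, then $D_k$ is a complete skew field, and column vectors form a right $D_k$-space. Call $u\in GL_d(D_k)$ **expanding** if $|u^{-n}|\to0$.

**Lemma 2.1.** *Let $k$ be a perfect field and $\phi\in M_d(k\{\tau\})$. The module $M=k\{\tau\}^{1\times d}$, with $tm=m\phi$, is finitely generated over $k[t]$ if and only if $\phi$ is expanding.*

*Proof.* Choose generators $m_i$ that include the coordinate functions, and write
$$\tau m_i=\sum_j\sum_{l=0}^N c_{ijl}\,m_j\phi^l,\qquad c_{ijl}\in k.\tag{2.1}$$
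The norm $\mu(y)=\max_i|m_iy|$ on $D_k^d$ is equivalent to $|y|$. By (2.1), for each $y\ne0$ there is $1\le l\le N$ with $\mu(\phi^ly)\ge p\mu(y)$. Iteration gives $|\phi^ny|\ge cp^{n/N}|y|$ for a constant $c>0$. So $\phi$ is expanding.

Conversely, suppose $|\phi^{-n}|<1$. For $0\neq m\in M$, let $m'$ be the polynomial part of $m\phi^{-n}$. Then $|m'|<|m|$ and $|m-m'\phi^n|<|\phi^n|$. By induction, the elements of norm less than $|\phi^n|$ generate $M$. ∎

Let $k$ be algebraically closed and $u$ expanding. Let $t$ act on row vectors by right multiplication by $u$. The lattice $\sum_{n\ge0}k[[\sigma]]^{1\times d}u^{-n}$ is $t^{-1}$-adically complete, and is finite-dimensional modulo $t^{-1}$. So the row space is a finite-dimensional $k((t^{-1}))$-space with a bijective Frobenius-linear operator $\tau$.

By the Dieudonné–Manin theorem [La, §2.4 and Appendix B], every such object is a direct sum of the simple objects $k((t^{-1}))\{\tau\}/(\tau^r-t^s)$, with $r\geq 1$ and $\gcd(r,s)=1$. Here $s\ge1$, since $\sigma$ is topologically nilpotent. This gives three facts.

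- **(D1)** The matrix $u$ is conjugate to a block diagonal matrix $u_0$ whose blocks are companion matrices of polynomials $T^s-\tau^r$. Thus $u_0$ has entries in $\mathbb F_p[\tau]$, and some power of it is $\operatorname{diag}(\tau^{r_1},\dots,\tau^{r_d})$ with all $r_i\ge1$. Every $u$-stable subspace has a stable complement.
- **(D2)** Let $k'\supset k$ be algebraically closed, and let $u'$ be another expanding matrix over $D_k$. Every matrix $C$ over $D_{k'}$ with $uC=Cu'$ has entries in $D_k$. Applying this to projectors, every $u$-stable subspace of $D_{k'}^d$ is defined over $D_k$.
- **(D3)** The centralizer of $u$ is a finite-dimensional $\mathbb F_p((u^{-1}))$-algebra.

Both (D2) and (D3) follow from (D1), because $\tau^rc=c\tau^{r'}$ with $c\ne0$ forces $r=r'$ and $c\in\mathbb F_{p^r}((\sigma))$.

The numbers $r/s$ are the **slopes** of $u$. They are the values of $\lim n^{-1}\log_p|u^ny|$ for $y\ne0$. If a power of $u$ has invertible leading coefficient, there is only one slope. By [CM, Theorem 5.3], this applies to every pure $t$-module after a change of coordinates.

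### 2.2. $\theta$-modules

Over an algebraically closed field $k$, the ring $k\{\tau\}$ is left and right Euclidean, so matrices over it can be diagonalized by row and column operations. Hence connected subgroups and quotients of vector groups are vector groups. The functor
$$E\longmapsto\widehat E=\operatorname{Hom}(\mathbb G_a,E)\otimes_{k\{\tau\}}D_k$$
preserves dimensions and images, and takes identity components of kernels to kernels.

A **$\theta$-module** is a vector group $E$ with an expanding endomorphism $\phi$ such that every eigenvalue of $d\phi$ has the form $\theta^{p^n}$ with $n\ge0$. Abelian $t$-modules of generic characteristic are examples.

The class is closed under products, connected stable subgroups, quotients by such subgroups, and the replacement of $\phi$ by $\phi^p$. This replacement multiplies slopes by $p$. Since $a(\phi^p)=a(\phi)^p$ for $a\in A$, it preserves torsion and its primary components. Every nonzero $a\in A$ acts as an étale isogeny.

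*Torsion is dense in every $\theta$-module.* Indeed, let $H$ be the identity component of its closure. Since $H$ is divisible, torsion points of $E/H$ lift to torsion points, so there are finitely many. Hence $\phi$ has trivial kernel on $E/H$ and is an automorphism there. An automorphism of a nonzero vector group cannot be expanding, so $H=E$.

### 2.3. Heights and division points

Let $K$ be an infinite finitely generated field. Choose a smooth finitely generated $\mathbb F_p$-algebra $R$ with fraction field $K$; we may localize it finitely many times. Let $\bar R$ be its integral closure in $\bar K$.

Embed $\operatorname{Spec}R$ as a dense open subset of a normal polarized projective variety. Let $S$ be the finite set of boundary prime divisors. For $f\in\bar K$ and $v\in S$, put
$$\ell_v(f)=\max_{w}\bigl(-\deg(v)\,w(f)\bigr),\qquad h(f)=\max\bigl(0,\max_{v\in S}\ell_v(f)\bigr),$$
where $w$ runs over the extensions of $\operatorname{ord}_v$ to $\bar K$. The height of a tuple is the maximum of the heights of its entries. We have:

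- **(H1)** $\sum_{v\in S}\ell_v(f)\ge0$ for $0\ne f\in\bar R$.
- **(H2)** $\bar R$ has only finitely many elements of bounded height and bounded degree over $K$.

For (H1), apply the product formula to the norm of $f$. For (H2), the coefficients of the minimal polynomial lie in a fixed Riemann–Roch space, which is finite.

**Proposition 2.2.** *Let $\phi\in M_d(K\{\tau\})$ be expanding, and let $\Gamma_0\subset K^d$ be a finitely generated submodule. For suitable $R$ and $C$, every $\gamma\in\bar K^d$ that is torsion modulo $\Gamma_0$ is congruent modulo $\Gamma_0$ to a point of $\bar R^d$ of height at most $C$. Hence such points of bounded degree over $K$ lie in finitely many cosets of $\Gamma_0$.*

*Proof.* Let the $x_i$ generate $\Gamma_0$. After changing $\gamma$ modulo $\Gamma_0$, we have $a\gamma=\sum a_ix_i$, with $a$ monic of degree $n$ and $\deg a_i<n$. Writing $\lfloor\cdot\rfloor$ for the polynomial part, put
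$$\gamma_j=\lfloor a/t^j\rfloor\gamma-\sum_i\lfloor a_i/t^j\rfloor x_i\qquad(0\le j\le n).$$
Then $\gamma_0=0$ and $\gamma_n=\gamma$. Also $t\gamma_j-\gamma_{j-1}$ is an $\mathbb F_p$-linear combination of $\gamma$ and the $x_i$. So the finite $\mathbb F_p$-span $V$ of the $\gamma_j$ satisfies $tV\subset V+\sum\mathbb F_px_i$.

Take a relation (2.1) over $\bar K$. Let $\mathcal F$ be the finite set consisting of its coefficients and the elements $m_j(t^lx_i)$ with $l<N$. This set is independent of $\gamma$. Let $-\ell$ be any real valuation of $\bar K$, and put
$$c=\max(0,\max\ell(\mathcal F)),\qquad \mu=\max_{j,\ y\in V}\ell(m_j(y)).$$
Then (2.1) gives $p\mu\le c+\max(\mu,c)$, so $\mu\le c$. Choosing $R$ with $\mathcal F\subset\bar R$ gives both integrality and the height bound. Now apply (H2). ∎

*Proof of Theorem D.* By the proposition, every finite-rank submodule of $E(K)$ is finitely generated. In particular the torsion is finite. The countable torsion-free quotient is an increasing union of saturated finitely generated submodules. Each is a direct summand of the next, so the quotient is free.

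If its rank were finite, $E(K)$ would be finitely generated, and hence contained in $R^d$ for a finitely generated ring $R\subset K$. This is impossible, since an infinite field is not a finitely generated ring. ∎

## 3. Reduction to stabilizers

Let $E$ be a $\theta$-module and $I\subset\mathbb Z_{\ge0}$ a finite nonempty set. Give $E^I$ the endomorphism $\psi=(\phi^{p^i})_{i\in I}$. Let $B\subset E^I$ be a nonzero connected $\psi$-stable subgroup, with projections $f_i:B\to E$. Suppose that
$$B^I\longrightarrow E,\qquad (y_i)\longmapsto\sum_i f_i(y_i)\tag{3.1}$$
has finite kernel. We then call $H=(\sum_if_i)(B)$ an **elementary** subgroup of $E$.

Torsion is dense in $B$. So $H$ is nonzero and special, and $B$ and $H$ are defined over every algebraically closed field of definition of $E$.

Put $n=\max I$. The map (3.1) intertwines $(\psi^{p^{n-i}})_i$ with $\phi^{p^n}$. Since its kernel is finite, $\sum f_i(y_i)$ is torsion only if every $y_i$ is torsion.

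Let $\mathcal C$ be one of four classes of submodules: finitely generated, $\mathfrak p$-primary torsion for a fixed prime $\mathfrak p$ of $A$, torsion, or of finite rank.

**Lemma 3.1.** *For each elementary $H$ there are a $\theta$-module $E'$ and a homomorphism of algebraic groups $\pi:E\to E'$ such that*
$$(\ker\pi)^0=H,\qquad \pi^{-1}(E'_{\rm tors})=H+E_{\rm tors}.$$
*Moreover, $\pi$ maps each submodule of class $\mathcal C$ into a submodule of class $\mathcal C$.*

*Proof.* Consider the morphism of $\theta$-modules
$$\Phi:\prod_{l=-n}^n(B,\psi^{p^{n+l}})\longrightarrow\prod_{j=0}^n(E,\phi^{p^{n+j}}),\qquad \Phi(y)_j=\sum_{i\in I}f_i(y_{j-i}).$$
Let $E'$ be its cokernel, and let $\pi(x)$ be the class of $(x,\dots,x)$. Then $\pi(\Gamma)$ lies in the image of $\Gamma^{n+1}$, which proves the last assertion. Constant sequences $y$ show that $\pi(H)=0$.

Suppose $\pi(x)$ is torsion. The image of $\Phi$ is divisible, so $(x,\dots,x)\equiv\Phi(y)$ modulo torsion for some $y$. Subtracting consecutive coordinates shows that $\sum_if_i(y_{j-i}-y_{j-i-1})$ is torsion for $1\le j\le n$. Each difference is therefore torsion. Taking $i=n$ gives $y_{-n}\equiv\dots\equiv y_0$, so $x\equiv\sum f_i(y_0)\in H$.

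This argument holds over every algebraically closed extension. Since $E_{\rm tors}$ is countable, it also shows that $\ker\pi/H$ is finite. ∎

Consider the following statement.

> $\mathbf{St}(\mathcal C)$: Let $\Gamma$ be a submodule of class $\mathcal C$ in a $\theta$-module over any algebraically closed field. Every irreducible closed $X$ of positive dimension in which $X\cap\Gamma$ is dense is invariant under translation by an elementary subgroup.

**Lemma 3.2.** *If $\mathbf{St}(\mathcal C)$ holds, then every such $X$ is a translate of a special subgroup.*

*Proof.* Let the elementary subgroup $H$ stabilize $X$, and take $\pi$ from Lemma 3.1. Since $E/H\to E'$ is finite, $\pi(X)$ is closed of dimension $\dim X-\dim H$. By induction on dimension, $\pi(X)=\pi(x)+H'$ with $x\in X$ and $H'$ special.

By dimension, $X-x$ is the identity component of $\pi^{-1}(H')$. The preimage of the torsion of $H'$ is dense in $\pi^{-1}(H')$ and lies in $H+E_{\rm tors}$. Torsion is dense in $H$. It is therefore dense in $\pi^{-1}(H')$, and so in its identity component. ∎

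Theorem A thus follows from $\mathbf{St}(\text{finite rank})$, applied to the components of the closure of $X\cap\Gamma$.

## 4. Monodromy at infinity

Let $E\ne0$ be a $\theta$-module defined over a finitely generated field $K\ni\theta$. Choose $\beta\in GL_d(D_{\bar K})$ such that $\phi_0=\beta\phi\beta^{-1}$ has the form in (D1).

Let $\mathcal W$ be the group of automorphisms $w$ of $\bar K/K$ that act on $\bar{\mathbb F}_p$ as an integral power $\tau^{\deg w}$. Let $G$ be the profinite group $\ker(\deg)$. Put
$$\rho(w)=\beta\,w(\beta)^{-1}\tau^{\deg w}.$$
This commutes with $\phi_0$, so by (D2) it has entries in $D_{\bar{\mathbb F}_p}$. On such matrices $w$ acts as conjugation by $\tau^{\deg w}$. It follows that $\rho$ is a homomorphism.

**Lemma 4.1.** *For suitable $R$ the following holds at every maximal ideal $\mathfrak m$. Let $\kappa=R/\mathfrak m$ have $p^n$ elements, and let $\phi_{\mathfrak m},\theta_{\mathfrak m}$ denote the reductions. There are $w_{\mathfrak m}\in\mathcal W$ of degree $n$ and $P_{\mathfrak m}\in\mathbb F_p[t,T]$ such that:*

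1. *$P_{\mathfrak m}$ has constant leading coefficient in each variable;*
2. *$P_{\mathfrak m}(\phi_{\mathfrak m},\tau^n)=0$ and $P_{\mathfrak m}(\phi_0,\rho(w_{\mathfrak m}))=0$;*
3. *every root of $P_{\mathfrak m}(t,0)$ is an $\mathbb F_p$-conjugate of $\theta_{\mathfrak m}$.*

*Proof.* We first arrange that $\beta\in GL_d(D_{\bar R})$. Write $\phi_0^N=\operatorname{diag}(\tau^{r_i})$. Take truncations $\alpha$ of $\beta$ and $\alpha'$ of $\beta^{-1}$ long enough that $\alpha\alpha'$, $\alpha'\alpha$ and $b=\beta\alpha^{-1}$ are at distance less than $1$ from the identity, and that
$$\eta=\alpha\phi^N\alpha^{-1}-\phi_0^N$$
satisfies $|\eta|\le1$. Choose $R$ containing $\theta$ and the coefficients of $\phi$, with the coefficients of $\alpha,\alpha'$ in $\bar R$. Then $\alpha^{\pm1}$ and $\eta$ have entries in $D_{\bar R}$, and
$$\tau^{r_i}b_{ij}-b_{ij}\tau^{r_j}=(b\eta)_{ij}.$$
Write $b_{ij}=\sum_l b_{ijl}\sigma^l$ and compare coefficients of $\tau^{\max(r_i,r_j)-l}$. This gives a monic equation for $b_{ijl}$ over the ring generated by $\bar R$ and the coefficients of $b$ of order less than $l$. By induction all coefficients lie in $\bar R$. Since $|b-1|<1$, both $b$ and $\beta$ are invertible over $D_{\bar R}$.

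Choose a maximal ideal of $\bar R$ above $\mathfrak m$, with Frobenius element $w_{\mathfrak m}$. Identify its residue field with $\bar{\mathbb F}_p\subset\bar R$. Reduction gives
$$\phi_0=\bar\beta\phi_{\mathfrak m}\bar\beta^{-1},\qquad\rho(w_{\mathfrak m})=\bar\beta\tau^n\bar\beta^{-1}.$$
In particular $\phi_{\mathfrak m}$ is expanding.

Let $T$ act as $\tau^n$ on $M=\kappa\{\tau\}^{1\times d}$. This module is finite free over $\mathbb F_p[T]$. By Lemma 2.1 it is also finitely generated and torsion-free, hence free, over $\mathbb F_p[t]$. The characteristic polynomials of $t$ and of $T$ both generate its Fitting ideal over $\mathbb F_p[t,T]$, so they agree up to a constant. Take either as $P_{\mathfrak m}$. This gives (1) and (2). For (3), filter $M/\tau^nM$ by powers of $\tau$. On the graded pieces, $t$ acts by Frobenius twists of $d\phi_{\mathfrak m}$. ∎

Since $\theta$ is transcendental, all but finitely many elements of $\bar{\mathbb F}_p$ are conjugate to some $\theta_{\mathfrak m}$.

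**Lemma 4.2.** *The $\mathbb F_p$-span $J$ of the matrices $\rho(g)-1$, for $g\in G$, contains an invertible matrix.*

*Proof.* Note that $J$ is closed under multiplication. Put $F=\mathbb F_p((t^{-1}))$. By (D3), the regular representation embeds the centralizer of $\phi_0$ in some $M_N(\bar F)$, with $\phi_0$ acting as the scalar $t$.

Suppose the $\bar F$-span of $J$ does not contain $1$. Then the trivial representation of $G$ is a simple module for the algebra $\bar F+\bar FJ$. It therefore occurs as a composition factor of the faithful module $\bar F^N$. By Clifford's theorem, $G$ acts trivially on some simple $\mathcal W$-subquotient.

That subquotient is a character $w\mapsto c^{\deg w}$ with $c\in\bar F^\times$. So $P_{\mathfrak m}(t,c^{\deg w_{\mathfrak m}})=0$ for all $\mathfrak m$. Then $t$ is integral over $\mathbb F_p[c]$, and $c$ is transcendental. Extend the specialization $c\mapsto0$ to $\mathbb F_p[c,t]$. The image of $t$ is conjugate to every $\theta_{\mathfrak m}$, which is absurd.

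Thus $1=\sum a_iy_i$ with $a_i\in\bar F$ and $y_i\in J$. Reduce modulo a maximal ideal of the ring generated by the $a_i$ and the entries of the $y_i$. The residue field is finite, so the reduced $y_i$ generate a finite ring $J'$, not assumed to contain $1$.

Choose an idempotent $f\in J'$ of maximal rank and put $e=1-f$. The finite ring $eJ'e\subset J'$ has no nonzero idempotent, so it is nilpotent. Its linear span contains $e$, hence $e=0$. Some element of $J$ therefore reduces to $1$, and it has nonzero determinant. ∎

**Proposition 4.3.** *Let $\Omega\supset\bar K$ be algebraically closed, $H\subset E_\Omega$ a connected subgroup, and $G'\subset G$ an open subgroup. Suppose there is $0\ne v\in D_\Omega^d$ with*
$$(\rho(g)-1)v\in\beta\widehat H\qquad\text{for all }g\in G'.$$
*Then $H$ contains an elementary subgroup.*

*Proof.* Replace $K$ by a finitely generated extension inside $\Omega$, keeping the same $\beta$. We may then assume that $H$ is defined over $K$ and that $G'=G$. By adjoining finitely many coefficients of $\beta$, we may also assume $|\rho(g)-1|<1$ for all $g\in G$.

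**Step 1: a $\mathcal W$-stable subspace.** The span $W_0$ of the vectors $(\rho(g)-1)v$ is $G$-stable. Take an invertible $u\in J$. Then $0\ne uv\in W_0$, and $W_0$ is stable under the expanding matrix $u^{-1}$. By (D2), $W_0$ is defined over $D_{\bar{\mathbb F}_p}$.

We may now work over $D_{\bar K}$. For $w\in\mathcal W$ we have $w(W_0)=\tau^{\deg w}W_0$. Applying $w$ to $W_0\subset\beta\widehat H$ gives $\rho(w)W_0\subset\beta\widehat H$. So $\beta\widehat H$ contains a minimal nonzero $\rho(\mathcal W)$-stable subspace $W$.

**Step 2: the eigenvalues of $t$.** The space $V=\sum_{n\ge0}\phi_0^nW$ is a finite direct sum of copies of the representation $W$. Its ring $\mathcal M$ of $\mathcal W$-equivariant linear endomorphisms is therefore a matrix ring over a division ring. The centre $Z$ of $\mathcal M$ is a field, and it preserves $W$.

Put $t=\phi_0|_V\in\mathcal M$ and $F_{\mathfrak m}=\rho(w_{\mathfrak m})|_V$. Since $\mathcal M$ is simple with centre $Z$, the map $\mathcal M\otimes_ZZ[F_{\mathfrak m}]\to\operatorname{End}(V)$ is injective. Hence
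$$P_{\mathfrak m}(t\otimes1,\,1\otimes F_{\mathfrak m})=0\quad\text{in }Z[t]\otimes_ZZ[F_{\mathfrak m}].$$
By Lemma 4.1(1), both $t$ and $F_{\mathfrak m}$ are algebraic over $Z$.

Let $t_1,\dots,t_s\in\bar Z$ be the distinct roots of the minimal polynomial of $t$. They are transcendental over $\mathbb F_p$, because nonzero elements of $A$ act invertibly. If $\lambda$ is a root of the minimal polynomial of $F_{\mathfrak m}$, then $P_{\mathfrak m}(t_i,\lambda)=0$ for every $i$. So all $t_i$ are integral over $\mathbb F_p[\lambda]$.

Fix $i$, and let $f(t_1,t_i)=0$ be the irreducible relation over $\mathbb F_p$. Specializing $\lambda$ to $0$ shows that $f(\theta_{\mathfrak m},\theta_{\mathfrak m}^{p^m})=0$ for some integer $m$, depending on $\mathfrak m$. Thus, with a bounded number of exceptions, each $\alpha\in\mathbb F_{p^n}$ satisfies $f(\alpha,\alpha^{p^m})=0$ for some $|m|\le n/2$.

If no $f(T,T^{p^m})$ vanished identically, these equations would have $O(p^{n/2})$ solutions in total. This is impossible for large $n$. Therefore $t_i=t_1^{p^{m_i}}$, with distinct integers $m_i$.

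No two $t_i$ are conjugate over $Z$, because an automorphism taking $t_i$ to $t_i^{p^m}$, with $m\ne0$, has an infinite orbit. So each $t_i$ is purely inseparable over $Z$. Let $V=\bigoplus V_i$ be the primary decomposition. For large $N$, the element $z=t_1^{p^N}$ lies in $Z$ and acts on $V_i$ as $\phi_0^{p^{N-m_i}}$. Recall that $z$ preserves $W$.

**Step 3: the subgroup.** Put $I=\{N-m_i\}$ and $\psi=(\phi^{p^i})_{i\in I}$, and let $\Sigma:E^I\to E$ be the sum. Decompose the vectors of $W$ along the $V_i$ and apply $\beta^{-1}$. This gives a nonzero $\psi$-stable subspace of $\widehat E^I$ that $\Sigma$ maps into $\widehat H$. Hence the group $\bigcap_{n\ge0}\psi^{-n}\Sigma^{-1}(H)$ has positive dimension.

Inside it, choose a nonzero connected subgroup $B$ of least dimension that is stable under some $\psi^{p^m}$. After shifting $I$, assume $m=0$. Each projection $f_i:B\to E$ is zero or has finite kernel. Delete the indices with $f_i=0$.

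It remains to show that (3.1) has finite kernel. If not, take a minimal $I'\subset I$ such that its kernel on $B^{I'}$ has nonzero identity component $B'$. Then $|I'|\ge2$. Put $n=\max I$. For $i\in I'$, the projection
$$B'\longrightarrow(B,\psi^{p^{n-i}})$$
has finite kernel by minimality of $I'$, and is surjective by minimality of $B$. So these modules have the same slopes. But their largest slopes are different, a contradiction. ∎

## 5. Algebraic dependence for infinite series

**Lemma 5.1.** *Let $g_1,\dots,g_n$ be algebraically independent over a field $k$, and let $f\ne0$ be algebraic over $k(g)$. Let $d_0,d_1,\dots,d_n$ be the partial degrees of the irreducible relation between $f,g_1,\dots,g_n$. Choose rational numbers $a_i>nd_i/d_0$.*

*Then there are $N\ge1$ and $0\ne Q\in k[f,g]$ such that both $Q$ and $f^{2N}Q$ can be written as polynomials of degree less than $N$ in $f$ and less than $Na_i$ in each $g_i$.*

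*Proof.* Put $s=\sum d_i/a_i<d_0$, and take $N$ large with all $Na_i$ integral. Let $V_c\subset k[f,g]$ be spanned by the monomials of degree less than $cN$ in $f$ and less than $Na_i$ in $g_i$. Then
$$\dim V_c=cN\prod_iNa_i-(cN-d_0)\prod_i(Na_i-d_i)=N^n(d_0+cs)\prod_ia_i+O(N^{n-1}).$$
Since $2(d_0+s)>d_0+3s$, the subspaces $V_1$ and $f^{2N}V_1$ of $V_3$ meet nontrivially. ∎

Suppose a function $\ell$ satisfies $\ell(x+y)\le\max(\ell(x),\ell(y))$ and $\ell(xy)\le\ell(x)+\ell(y)$, with equality in the latter when $x=f$. Suppose also that $\ell\le0$ on the coefficients of the two polynomials. Writing $\ell^+=\max(0,\ell)$ and estimating both polynomials, we get
$$\ell(Q)+N\ell^+(f)\le N\sum_ia_i\ell^+(g_i).\tag{5.1}$$

Now let $k\subset\Omega$ be algebraically closed fields of characteristic $p$, with transcendence basis $z=(z_1,\dots,z_n)$, $n\geq1$. For a transcendence basis $g\in\Omega^n$ put
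$$[g]=\frac{[L:k(g)]}{[L:k(z)]},$$
where $L$ is any finite extension of $k(z,g)$. Put $[g]=0$ for all other $g\in\Omega^n$.

Write $g_{i\to f}$ for $g$ with its $i$-th entry replaced by $f$. In the notation of Lemma 5.1,
$$[g_{i\to f}]/[g]=d_i/d_0.\tag{5.2}$$
These ratios can be computed over any subfield with algebraic closure $k$. Indeed, an irreducible polynomial over that subfield factors over $k$ into conjugate factors, possibly repeated.

Fix an algebraically independent tuple $e\in\Omega^{n-1}$. On a finite extension $L$ of $k(z,e)$, the function $f\mapsto[f,e]$ is a constant multiple of the degree of the polar divisor of $f$ in the function field $L/k(e)$. Thus $[f,e]=\sum_\ell\ell^+(f)$, where the $-\ell$ are normalized valuations satisfying the product formula. Consequently
$$[f+f',e]\le[f,e]+[f',e],\qquad[af,e]=|a|\,[f,e]\quad(a\in k[\tau,\sigma]).\tag{5.3}$$
Sum (5.1) over these valuations, use (5.2), and let $a_i$ decrease to $nd_i/d_0$. This gives
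$$[g]\,[f,e]\le n\sum_i[g_{i\to f}]\,[g_i,e].\tag{5.4}$$
These formulas hold trivially in the degenerate cases.

Define the seminorm $\|f\|=\sum_i[z_{i\to f}]$, and let $\widehat\Omega_k$ be the Hausdorff completion of the additive group of $\Omega$. By (5.3) it is a left $D_k$-vector space.

Repeated use of (5.4) with $g=z$ gives $[f_1,\dots,f_n]\le n^n\prod\|f_i\|$. Together with (5.3), this shows that the bracket is uniformly continuous on bounded sets. It therefore extends to $\widehat\Omega_k$, and (5.3) and (5.4) persist, now for $a\in D_k$.

By (5.4), the tuples with nonzero bracket satisfy the basis exchange axiom. They are thus the bases of a matroid of rank $n$ on $\widehat\Omega_k$. Write $\operatorname{rk}$ and $\operatorname{cl}$ for its rank and closure, and put $\operatorname{rk}(a\mid b)=\operatorname{rk}(a,b)-\operatorname{rk}(b)$. As in any matroid, this is subadditive in $a$ and does not increase when $b$ grows. Also
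$$\operatorname{rk}(a\mid b,c)-\operatorname{rk}(a\mid c)=\operatorname{rk}(b\mid a,c)-\operatorname{rk}(b\mid c).\tag{5.5}$$

**Lemma 5.2.**

1. *Closed sets of the matroid are $D_k$-subspaces. On subsets of $\Omega$, rank is transcendence degree over $k$.*
2. *An automorphism of $\Omega$ preserving $k$ extends to a continuous semilinear automorphism of $\widehat\Omega_k$ that preserves rank.*
3. *Ranks do not change when $\Omega$ is enlarged.*
4. *For an algebraically closed field $k\subset k'\subsetneq\Omega$, there is a natural $D_k$-linear map $\widehat\Omega_k\to\widehat\Omega_{k'}$, and $\operatorname{rk}_{k'}(a)=\operatorname{rk}_k(a\mid k')$.*

*Proof.* (1) Closed sets are intersections of sets $\{f:[f,e]=0\}$, which are subspaces by (5.3). Any independent set can be completed to a basis using entries of $z$. This gives the second assertion.

(2) The automorphism multiplies all brackets by one positive constant. The bound $[f]\le n^n\prod\|f_i\|$ then shows that it and its inverse are continuous.

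(3) Use a transcendence basis $(z,z')$ of the larger field. For $g\in\Omega^n$ and $f\in\Omega$, we have $[g,z']=[g]$ and $[z,z'_{i\to f}]=0$. So the seminorms agree on $\Omega$, and these identities extend to its completion. In either matroid, a subset of that completion is therefore independent exactly when entries of $z$ complete it to a tuple $g$ with $[g]\ne0$.

(4) Changing $z$ only rescales the bracket and gives an equivalent seminorm. So take $z=(z',\delta)$, with $\delta$ a transcendence basis of $k'/k$. Then $[g]_{k'}=[g,\delta]_k$. Indeed, both sides equal $1$ at $g=z'$. By (5.2) and the remark following it, they change by the same factor when one entry of a transcendence basis is exchanged. The identity gives continuity and extends to the completions. Completing independent sets by entries of $z'$ gives the rank formula. ∎

## 6. Taylor expansions of points of large height

In §§6–7, $\Gamma$ is finitely generated, $X$ is irreducible of positive dimension, and $X\cap\Gamma$ is dense in $X$.

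Choose a finitely generated field $K\ni\theta$ over which $E$, $X$ and the points of $\Gamma$ are defined. Choose $R$ étale over a polynomial ring $\mathbb F_p[x_1,\dots,x_r]$, containing the coefficients of $\phi$, and with $\Gamma\subset R^d$. Keep $\beta,\rho,G$ from §4.

The substitution $x\mapsto x+\epsilon$ extends uniquely to a Taylor homomorphism
$$\iota:K^{\rm sep}\to K^{\rm sep}[[\epsilon]],\qquad\iota(f)=\sum_i\partial_i(f)\epsilon^i,\qquad \partial_0f=f,$$
where $i$ is a multi-index. Extend $\iota$ to $\bar K$ by taking $p$-th roots. Then $\partial_iR\subset R$, and
$$h(\partial_if)\le h(f)+C_i\qquad(f\in K).\tag{6.1}$$
Indeed, $\partial_i$ is $K^{p^m}$-linear for large $m$, and each valuation ring $\mathcal O_v$ is finite over $\mathcal O_v^{p^m}$.

Choose an ultrafilter on the countable set $X\cap\Gamma$ containing the trace of every dense open subset of $X$. Stars denote ultrapowers. The identity map of $X\cap\Gamma$ defines a point $\gamma\in{}^*\Gamma$, which is a generic point of $X$ over $\bar K$. By (H2), $h(\gamma)$ is infinite.

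For $f\in{}^*\bar K$ put
$$\lambda_v(f)=\lim\frac{\ell_v(f)}{h(\gamma)},\qquad\lambda(f)=\max\bigl(0,\max_v\lambda_v(f)\bigr),$$
with limits along the ultrafilter. Thus $\lambda(\gamma)=1$.

Let $\mathcal A$ consist of the $f$ with $\lambda(f)<\infty$ such that $cf\in{}^*\bar R$ for some $0\ne c\in R$. It is a perfect $\bar K$-algebra, and $\lambda(af)=|a|\lambda(f)$ for $a\in\bar K[\tau,\sigma]$. Its Hausdorff completion $\widehat{\mathcal A}$ for the additive seminorm $\lambda$ is therefore a normed $D_{\bar K}$-space.

Take $d$ independent tuples of variables $\epsilon_1,\dots,\epsilon_d$, with corresponding Taylor maps $\iota_1,\dots,\iota_d$. Let $\iota_0$ be the inclusion as constant series. Let $\mathcal B$ be the perfect closure of the ring of series in $\mathcal A[[\epsilon_1,\dots,\epsilon_d]]$ whose coefficients have bounded $\lambda$. Extend $\lambda_v$ and $\lambda$ to the domain $\mathcal B$ by taking suprema over coefficients. Applying (H1) to one nonzero coefficient gives
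$$\sum_{v\in S}\lambda_v(Q)\ge0\qquad(0\ne Q\in\mathcal B).\tag{6.2}$$
The seminorm $\lambda$ vanishes on the perfect closure $k_0$ of $\bar K[[\epsilon_1,\dots,\epsilon_d]]$. So the completion $\widehat{\mathcal B}$ is a $D_{k_0}$-module.

Put
$$\gamma_j=\iota_j(\gamma),\qquad\beta_j=\iota_j(\beta)\qquad(0\le j\le d).$$
By (6.1), $\gamma_j\in\mathcal B^d$ and $\lambda(\gamma_j)\le1$. Since $\iota_j$ is a field embedding of ${}^*K$, the point $\gamma_j$ is generic on $\iota_j(X)$ over $\iota_j(\bar K)$.

**Lemma 6.1.** *In $\widehat{\mathcal B}^d$ we have $\beta_j\gamma_j=\beta_0\gamma_0$.*

*Proof.* Write $\iota=\iota_j$, $\epsilon=\epsilon_j$ and $\phi_\epsilon=\iota(\phi)$. The rule $\tau\epsilon=\epsilon^p\tau$ has the following consequence.

> (†) If a series $Z$ has no constant term, then only the terms $c\tau^m$ of $\phi_\epsilon^n$ with $p^m\le\deg i$ contribute to the coefficient of $\epsilon^i$ in $\phi_\epsilon^nZ$.

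**Step 1: a limit operator.** We have
$$\phi_\epsilon^{n+1}\phi^{-n-1}-\phi_\epsilon^n\phi^{-n}=\phi_\epsilon^n(\phi_\epsilon-\phi)\phi^{-n-1}.$$
By (†), the coefficient of $\epsilon^i$ here has norm at most $(\deg i)|\phi||\phi^{-n-1}|$. Hence $\phi_\epsilon^n\phi^{-n}$ converges coefficientwise to a formal series
$$U=\sum_i\epsilon^iU_i,\qquad U_i\in M_d(D_{\bar K}),\qquad U_0=1,\qquad\phi_\epsilon U=U\phi.$$

**Step 2: $\partial_i\gamma=U_i\gamma$ in $\widehat{\mathcal A}^d$.** Fix $n$. Since $\Gamma/\phi^n\Gamma$ is finite, we can write $\gamma=\phi^n\gamma'+\delta$ with $\gamma'\in{}^*\Gamma$ and $\delta\in\Gamma$.

Take a truncation $\alpha$ of $\phi^{-n}$ with $|1-\alpha\phi^n|<1$. The identity $\gamma'=\alpha(\gamma-\delta)+(1-\alpha\phi^n)\gamma'$ shows that $h(\gamma')=O(h(\gamma))$. So $\gamma'\in\mathcal A^d$. In the completion $\gamma'=\phi^{-n}\gamma$, and hence $\lambda(\gamma')\le|\phi^{-n}|$. Now
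$$\iota(\gamma)=\phi_\epsilon^n\gamma'+\phi_\epsilon^n(\iota(\gamma')-\gamma')+\iota(\delta).$$
By (†) and (6.1), the coefficient of $\epsilon^i$ in the middle term has size at most $(\deg i)|\phi^{-n}|$. The last term has size zero. Letting $n\to\infty$ proves the claim.

**Step 3: boundedness.** Let $y$ be a maximal $D_{\bar K}$-linearly independent subtuple of $\gamma$ in $\widehat{\mathcal A}$, and write $\gamma=Cy$ there. All norms on a finite-dimensional space over a complete valued skew field are equivalent. Since $\lambda(U_iCy)=\lambda(\partial_i\gamma)\le1$, the matrices $U_iC$ are bounded.

So $UC$ is a matrix over $D_{k_0}$. Truncating it after $\sigma^m$ and applying it to $y$ gives every coefficient of $\iota(\gamma)$ with error at most $p^{-m}$. Therefore
$$\iota(\gamma)=(UC)y\quad\text{in }\widehat{\mathcal B}^d.$$

**Step 4: comparison with $\beta$.** The subspace
$$W=\{v\in D_{\bar K}^d:\ \sup_i|U_iv|<\infty\}$$
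is $\phi$-stable, because $U\phi=\phi_\epsilon U$. It contains the columns of $C$. Let the columns of $B$ be a basis of $W$, so that $\phi B=B\psi$ with $\psi$ expanding.

The matrix $B'=\iota(\beta)(UB)$ satisfies $\phi_0B'=B'\psi$. By (D2) it has entries in $D_{\bar K}$. Setting $\epsilon=0$ gives $B'=\beta B$. Hence $\iota(\beta)(UC)=\beta C$, and Step 3 gives the lemma. ∎

Work inside an algebraic closure of $\operatorname{Frac}\mathcal B$. Let $k$ be the algebraic closure of the compositum of the fields $\iota_j(\bar K)$, for $0\le j\le d$. Let $\Omega$ be the algebraic closure of $k(\gamma_0,\dots,\gamma_d)$. In the completion of §5, define
$$\omega=\beta_0\gamma_0,\qquad\xi_j=\beta_j\gamma_j-\omega\ \in\ \widehat\Omega_k^{\,d}.$$

**Proposition 6.2.** $\operatorname{rk}(\gamma_0\mid\xi_1,\dots,\xi_d)>0$.

*Proof.* Choose a coordinate $f$ of $\gamma_0$ with $\lambda(f)=1$, and suppose $f\in\operatorname{cl}(\xi_1,\dots,\xi_d)$. Choose a maximal independent set $g_1,\dots,g_l$ of coordinates of the $\xi_j$. Complete it to a basis $g=(g_1,\dots,g_n)$ using coordinates of the $\gamma_j$. Then $[g]>0$, and $[g_{i\to f}]=0$ for $i>l$.

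Truncating $\beta$ after $\sigma^m$ gives tuples $g^{(m)}$ in $\mathcal B\cap\Omega$ that converge to $g$ in $\widehat\Omega_k$. By Lemma 6.1, $\lambda(g_i^{(m)})\to0$ for $i\le l$. For $i>l$ we have $\lambda(g_i^{(m)})\le1$.

For large $m$, apply Lemma 5.1 to $f$ and $g^{(m)}$ over the compositum of the $\iota_j(\bar K)$. Clear denominators so that the coefficients lie in $k_0$. Since $f\in{}^*K$, we have $\lambda_v(fQ)=\lambda_v(f)+\lambda_v(Q)$ for all $Q\in\mathcal B$. So (5.1) applies to each $\lambda_v$. Summing over $S$ and using (6.2) and (5.2), we obtain
$$1\le\sum_{v\in S}\lambda_v^+(f)\le n|S|\sum_{i=1}^n\frac{[g^{(m)}_{i\to f}]}{[g^{(m)}]}\,\lambda(g_i^{(m)}).$$
Every term on the right tends to zero, a contradiction. ∎

## 7. Finitely generated submodules

**Proposition 7.1.** $\mathbf{St}(\text{finitely generated})$ *holds.*

*Proof.* **Step 1: a rank that does not drop.** The $d+1$ integers $\operatorname{rk}(\gamma_0\mid\xi_1,\dots,\xi_j)$, for $0\le j\le d$, are non-increasing. By Proposition 6.2 they lie between $1$ and $d$. So for some $j\ge1$, with $\Xi=(\xi_1,\dots,\xi_{j-1})$,
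$$\operatorname{rk}(\gamma_0\mid\Xi,\xi_j)=\operatorname{rk}(\gamma_0\mid\Xi)>0.$$
Let $L$ be the algebraic closure of $k(\gamma_0,\dots,\gamma_{j-1})$. Let $Y\subset\iota_j(X)$ be the locus of $\gamma_j$ over $L$, that is, the smallest subvariety defined over $L$ that contains it. Since $\operatorname{cl}(\Xi,\gamma_0)=\operatorname{cl}(L)$, formula (5.5) gives
$$\operatorname{rk}(\xi_j\mid\Xi)=\operatorname{rk}(\gamma_j\mid L)=\dim Y.\tag{7.1}$$
Let $H$ be the identity component of the stabilizer of $Y$. We will verify the hypothesis of Proposition 4.3 for $H$. By Lemma 5.2(3) we may enlarge $\Omega$ to contain any finite number of independent generic points of $Y$.

**Step 2: conjugation.** Let $L_0$ be the algebraic closure of the field generated by $\gamma_0,\dots,\gamma_{j-1}$ and the $\iota_i(\bar K)$ with $i\ne j$. None of these generators involves $\epsilon_j$. So $L_0$ and $\iota_j(\bar K)$ are algebraically independent, hence linearly disjoint, over $\bar{\mathbb F}_p$. Also $L$ is the algebraic closure of their compositum.

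Restriction therefore gives a surjection $\operatorname{Aut}(L/L_0\iota_j(K))\to G$. The automorphisms preserving $Y$ form an open subgroup, and its image $G'\subset G$ is open.

Let $g\in G'$, and let $y$ be a generic point of $Y$ over $L$. There is an automorphism of $\Omega$ that fixes $L_0$, induces $g$, and takes $\gamma_j$ to $y$. It preserves $k$, fixes $\Xi$ and $\omega$, and takes $\beta_j$ to $\rho(g)^{-1}\beta_j$. Apply it to (7.1) and multiply by the invertible matrix $\beta_j^{-1}\rho(g)$. We get
$$\operatorname{rk}\bigl(y-\beta_j^{-1}\rho(g)\omega\ \big|\ \Xi\bigr)=\dim Y.\tag{7.2}$$

**Step 3: many independent points.** For $g\in G'$ put
$$V_g=\{v\in D_L^d:(\rho(g)-1)v\in\beta_j\widehat H\}.$$
Choose $g_1,\dots,g_d\in G'$ with $\bigcap_aV_{g_a}=\bigcap_{g\in G'}V_g$, and put $g_0=1$.

Suppose $Y$ is defined by polynomials of degree at most $e$, and let $N$ be the dimension of the space of all polynomials of degree at most $e$. Take independent generic points $y_{a,i}$ of $Y$ over $L$, for $0\le a\le d$ and $0\le i\le N$. Let $\eta$ be the collection of all
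$$\eta_{a,i}=y_{a,i}-\beta_j^{-1}\rho(g_a)\omega.$$
By (7.2), subadditivity and independence,
$$\operatorname{rk}(\eta\mid\Xi)\le(d+1)(N+1)\dim Y=\operatorname{rk}(\eta\mid\Xi,\gamma_0).$$
By (5.5), $\operatorname{rk}(\gamma_0\mid\Xi,\eta)\geq\operatorname{rk}(\gamma_0\mid\Xi)>0$. In particular $\operatorname{rk}(\omega\mid\eta)>0$.

Let $k'$ be the algebraic closure of the field generated over $k$ by the differences $y_{a,i}-y_{a,0}=\eta_{a,i}-\eta_{a,0}$. Then $k'\subset\operatorname{cl}(\eta)$. So $k'\neq\Omega$, and Lemma 5.2(4) gives
$$\operatorname{rk}_{k'}(\omega\mid\eta)>0.\tag{7.3}$$

**Step 4: the differences determine the translates.** For fixed $a$, the $N$ points $y_{a,i}-y_{a,0}$, with $i\ge1$, are independent generic points of $Y-y_{a,0}$. The space of polynomials of degree at most $e$ vanishing at the first $i$ of them shrinks strictly with $i$, until all its members vanish on $Y-y_{a,0}$. Hence $Y-y_{a,0}$ is defined over $k'$.

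So $H$ is defined over $k'$, and we can choose the quotient map $\pi:\mathbb G_a^d\to\mathbb G_a^d/H$ over $k'$. The set of translations carrying $Y-y_{a,0}$ to $Y-y_{0,0}$ is also defined over $k'$. It is a finite union of $H$-cosets, and it contains $y_{a,0}-y_{0,0}$. Thus $\pi(y_{a,0}-y_{0,0})$ has coordinates in $k'$ and vanishes in $\widehat\Omega_{k'}$. In that completion,
$$\pi\beta_j^{-1}(\rho(g_a)-1)\,\omega=-\pi(\eta_{a,0}-\eta_{0,0}).$$

If the matrices $\pi\beta_j^{-1}(\rho(g_a)-1)$ had trivial common kernel, the matrix obtained by stacking them would have a left inverse over $D_{k'}$. Every coordinate of $\omega$ would then lie in $\operatorname{cl}_{k'}(\eta)$, contradicting (7.3). Hence $\bigcap_{g\in G'}V_g\ne0$.

By Proposition 4.3, applied to $\iota_j(E)$, the group $H$ contains an elementary subgroup $H_1$. It is defined over $\iota_j(\bar K)$, and
$$\gamma_j+H_1\subset Y\subset\iota_j(X).$$
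Since $\gamma_j$ is generic over that field, $H_1$ stabilizes $\iota_j(X)$. Transporting back by $\iota_j$ finishes the proof. ∎

## 8. Torsion and division points

We now prove $\mathbf{St}$ for primary torsion, for all torsion, and for finite rank, in that order.

In each case suppose that $(E,\Gamma,X)$ is a counterexample. Choose a finitely generated $\Gamma_0\subset\Gamma$ with $\Gamma/\Gamma_0$ torsion. Choose a finitely generated field $K\ni\theta$ over which $E$, $X$ and the points of $\Gamma_0$ are defined. Then $\Gamma$ is a countable subset of $E(K^{\rm sep})$.

Form the ultrapower and the point $\gamma\in{}^*(X\cap\Gamma)$ as in §6. This ultrapower is $\aleph_1$-saturated. Call a point *generic* if it is a generic point of $X$ over $\bar K$. Elementary subgroups are defined over $\bar K$, so our assumption gives:

> (‡) No translate of an elementary subgroup through a generic point is contained in $X$.

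**Lemma 8.1.** *Let $s\in\operatorname{Aut}(\bar K/K)$ act componentwise on ${}^*\bar K$. Let $P\in\mathbb F_p[t,T]$ have nonzero constant leading coefficient in each variable. Then $aP(t,s)\gamma\ne0$ for every $0\ne a\in A$.*

*Proof.* Otherwise the generic points $s^n\gamma$, for $n\ge0$, lie in the module generated by finitely many of them and $E[a]$. If infinitely many were distinct, their closure would have a positive-dimensional component. Proposition 7.1, over the field ${}^*\bar K$, would then contradict (‡).

So $s^n\gamma=\gamma$ for some $n\ge1$. The resultant $b=\operatorname{Res}_T(P,T^n-1)\in A$ is nonzero, because $P$ has constant leading coefficient in $t$. Thus $ab\gamma=0$, and $\gamma\in E(\bar K)$. This contradicts genericity. ∎

**Lemma 8.2.** *Let $\mathcal T$ be $E[\mathfrak p^\infty]$ or $E_{\rm tors}$, and assume that $\mathbf{St}$ is known for the corresponding class. If $\Theta\subset{}^*\mathcal T$ is internal and every point of $\gamma+\Theta$ is generic, then $\Theta$ is finite.*

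*Proof.* Otherwise let $Y$ be a positive-dimensional component of the Zariski closure of $\Theta$. Since $Y\cap\Theta$ is dense in $Y$, the variety $Y$ is defined over $\bar K(\zeta_1,\dots,\zeta_m)$ for some $\zeta_i\in\Theta$. By saturation, some $\zeta\in Y\cap\Theta$ is a generic point of $Y$ over this countable field.

The locus of $(\zeta,\zeta_1,\dots,\zeta_m)$ over $\bar K$ has a dense set of points in $\mathcal T^{m+1}$. By Lemma 3.2 it is a coset of a subgroup defined over $\bar K$. The variety $Y$ is a component of its fibre over $(\zeta_1,\dots,\zeta_m)$. Hence $Y=\zeta+H$, with $H$ connected, nonzero and defined over $\bar K$.

Points of ${}^*\mathcal T$ are dense in $H$, so points of $\mathcal T$ are too. By $\mathbf{St}$, the group $H$ contains an elementary subgroup. Since $\gamma+\zeta+H\subset X$, this contradicts (‡). ∎

### Reduction at a finite place

Choose $R$ as in Lemma 4.1, with $E_{\rm tors}\subset\bar R^d$ as in Proposition 2.2. Fix a maximal ideal $\mathfrak m$ with residue field $\kappa$. Sending local parameters to algebraically independent series in $u\kappa[[u]]$ embeds $R$ in $\kappa[[u]]$.

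Extend this to an embedding of $\bar K$ in an algebraic closure of $\kappa((u))$. We obtain a valuation $\operatorname{ord}$, an inertia group $\mathcal I$ and a Frobenius lift $s$, all acting on or defined on $\bar K$.

Let $\mathcal T_{\mathfrak m}$ be the group of torsion points with zero reduction. For every torsion point $\zeta$, Lemma 4.1(2) and the definition of inertia give
$$P_{\mathfrak m}(t,s)\zeta\in\mathcal T_{\mathfrak m},\qquad g\zeta-\zeta\in\mathcal T_{\mathfrak m}\quad(g\in\mathcal I).\tag{8.1}$$
Let $\mathfrak p_{\mathfrak m}\in A$ be the minimal polynomial of $\theta_{\mathfrak m}$.

**Lemma 8.3.** *The module $\mathcal T_{\mathfrak m}$ is $\mathfrak p_{\mathfrak m}$-primary. For each $N$, it has only finitely many points whose inertia orbit has at most $N$ elements.*

*Proof.* The derivative of $b=\mathfrak p_{\mathfrak m}^d$ vanishes modulo $\mathfrak m$. So for $\zeta\in\mathcal T_{\mathfrak m}$,
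$$\operatorname{ord}(b\zeta)\ge\min(\operatorname{ord}\zeta+1,\ p\operatorname{ord}\zeta).$$
Since $A\zeta$ is finite, $b^n\zeta=0$ for some $n$. The last nonzero iterate lies in the finite set $E[b]$, so its valuation is bounded. An inertia orbit of size at most $N$ forces $\operatorname{ord}\zeta\ge1/N$. The displayed inequality then bounds the least such $n$ in terms of $N$. ∎

### End of the proof of Theorem A

**Primary torsion.** Suppose $\Gamma\subset E[\mathfrak p^\infty]$. Choose $\mathfrak m$ with $\mathfrak p_{\mathfrak m}\ne\mathfrak p$. By (8.1) and Lemma 8.3, $P_{\mathfrak m}(t,s)\gamma=0$. This contradicts Lemma 8.1.

**All torsion.** Suppose $\Gamma\subset E_{\rm tors}$, and choose any $\mathfrak m$. Let $\Theta$ be the ultraproduct of the sets $\mathcal Ix-x$, for $x\in X\cap\Gamma$. It lies in ${}^*E[\mathfrak p_{\mathfrak m}^\infty]$. The points of $\gamma+\Theta$ satisfy the same equations over $K$ as $\gamma$, so they are generic. By Lemma 8.2, $|\mathcal Ix|$ is bounded on a set in the ultrafilter.

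Since $s$ normalizes $\mathcal I$, the points $P_{\mathfrak m}(t,s)x$ also have bounded inertia orbits on that set. By (8.1) and Lemma 8.3 they take finitely many values. So a nonzero $a\in A$ kills $P_{\mathfrak m}(t,s)\gamma$, contradicting Lemma 8.1.

**Finite rank.** For $x\in\Gamma$ and $g\in\operatorname{Aut}(\bar K/K)$, the point $gx-x$ is torsion. Apply Lemma 8.2, with $\mathcal T=E_{\rm tors}$, to the ultraproduct of the sets $\operatorname{Aut}(\bar K/K)x-x$.

It follows that $[K(x):K]$ is bounded on a set in the ultrafilter. That set is dense in $X$. By Proposition 2.2 it lies in a finitely generated submodule. Proposition 7.1 now shows that an elementary subgroup stabilizes $X$, a contradiction.

This proves $\mathbf{St}(\text{finite rank})$, and Lemma 3.2 gives Theorem A. ∎

## 9. The special subgroups

**Proposition 9.1.** *In a non-resonant $\theta$-module, a connected subgroup is special if and only if it is stable under $\phi^{p^n}$ for some $n$.*

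*Proof.* A stable subgroup has dense torsion by §2.2.

For the converse, first consider an elementary subgroup with data $(I,B)$. If $\mu$ is a slope of $B$, then $\mu/p^i$ is a slope of $E$ for every $i\in I$. Non-resonance forces $I=\{i\}$, so the elementary subgroup is stable under $\phi^{p^i}$.

Now let $H\ne0$ be special. By $\mathbf{St}(\text{torsion})$ it contains an elementary subgroup $H_1$, stable under some $\phi^{p^i}$. The $\theta$-module $(E/H_1,\phi^{p^i})$ is non-resonant, and $H/H_1$ is special in it. Conclude by induction on dimension. ∎

*Proof of Theorem B.* Stable subgroups are special by Proposition 9.1. Conversely, let $H$ be special. It is stable under $\psi=\phi^{p^n}$ for some $n\ge\nu$, and $d\psi$ is the scalar $\theta^{p^n}$.

Let $b$ be any endomorphism that commutes with $\phi$ and has scalar derivative. The composite
$$f:H\xrightarrow{\,b\,}E\longrightarrow E/H$$
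commutes with $\psi$ and has zero derivative. If $f\ne0$, its lowest term is $C\tau^m$ with $C\ne0$ and $m\ge1$. Commutation gives $\theta^{p^n}C=\theta^{p^{n+m}}C$, which is impossible. So $bH\subset H$. Apply this to $b=\phi^{p^\nu}$ and to $b\in\mathbb F_q$. ∎

*Proof of Corollary C.* The ring $\mathbf A$ is finite over $\mathbb F_q[t]$ for any nonconstant $t\in\mathbf A$, so Theorem A applies.

In case (1), $E$ is non-resonant and every element of $\mathbf A$ acts with scalar derivative. The preceding proof shows that special subgroups are $\mathbf A$-stable.

In case (2), the stated endomorphism makes $E$ a $\theta$-module with the same torsion points. Its slopes all have the same $p$-adic valuation, so it is non-resonant. Proposition 9.1 applies. ∎
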